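\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\QG}{\Q\langle\Gamma\rangle}
\newcommand{\y}{\mathbf y}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\Ob}{\mathcal O}

\begin{document}

\title{Weighted String Transducers and Polynomials: \\
    Decidability of Equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that the equivalence of copyless streaming string
transducers with rational weights is decidable. Thus it can be
decided whether two probabilistic transducers give the same output
distribution on every input, and whether two nondeterministic ones
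give the same multiset of outputs. If the number of registers is
fixed, then inequivalent transducers differ on an input of quadratic
length and the problem is in coRP. The proof represents words by
polynomials and shows that a nonzero output is detected by small
matrices.
\end{abstract}

\section{Introduction}

A streaming string transducer reads its input once and builds its
output in finitely many registers. The registers can be extended at
both ends, permuted and concatenated, but not copied. The model was
introduced by Alur and \v Cern\'y \cite{AlCe10}. Both its
deterministic and its nondeterministic version define exactly the
corresponding transductions of monadic second-order logic
\cite{AlCe10,AlDe11}.

Equivalence is decidable for deterministic and functional
transducers \cite{AlCe11,AlDe11} and, more generally, when the number
of outputs for each input is bounded by a constant
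\cite{MuPu19,Fi25}. Without such a bound it is undecidable, even for
ordinary finite transducers \cite{Gr68}. The situation is different
if the outputs are counted with their multiplicities or
probabilities. Harju and Karhum\"aki \cite{HaKa91} proved that the
multiplicity equivalence of multitape automata is decidable, and
Worrell \cite{Wo13} gave a randomized polynomial time algorithm for a
fixed number of tapes. These results cover finite transducers, and
also transducers whose registers are kept apart like tapes.

It is natural to ask whether the problem stays decidable when the
registers are concatenated. To our knowledge this has been open. The
difficulty is that the boundaries between the registers cannot be
seen in the output, so runs that write the same word in completely
different orders must be counted together. The same difficulty occurs
in the multiplicity equivalence problem of context-free grammars,
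which is a long-standing open problem. There the theorem of Harju and
Karhum\"aki applies to linear grammars in which the middle of the
word is marked, see \cite{Ba23}.

In this article we solve the problem for all copyless transducers
with rational weights. As a consequence, multiplicity equivalence is
decidable for nonbranching multiple context-free grammars, with any
number of components and without markers. The problem for general
context-free grammars remains open.

The weighted outputs on one input form a noncommutative polynomial.
If the output letters are replaced by $m \times m$ matrices, then a
transducer with $k$ registers becomes a weighted automaton of
dimension $O(m^{2k})$, and the equivalence of these is easy to
decide. However, a nonzero polynomial can vanish on all $m \times m$
matrices. This obstacle has been discussed for grammars by Makarov
\cite{Ma22}. It is known to disappear when $m$ is larger than half of
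the degree \cite{AmLe50,BoWe05}, or about the logarithm of the number
of terms \cite{Ar19}. For an input of length $\ell$, both of these
bounds are linear in $\ell$. We prove that $m = \ell^{o(1)}$ is
enough. The length of a shortest input separating two transducers
then satisfies $\ell = O(m^{2k}) = \ell^{o(1)}$, and this bounds
$\ell$.

The article is organized as follows. In Sect. \ref{sect:basic} we
define the transducers and describe their outputs by branching
programs, which may write the letters in many different orders.

In Sect. \ref{sect:poly} we associate a commutative polynomial with
every word. If we cut words into $D$ factors and test each factor
with its own $m \times m$ matrices, then the obvious combined test
has dimension $Dm$. We show that dimension $cm$ is sufficient, if $D
\leq m$ and the factors can be colored with $c$ colors so that a
certain polynomial does not vanish modulo 2.

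Section \ref{sect:comb} contains two combinatorial lemmas. They are
used in Sect. \ref{sect:color}, where we prove that few colors are
needed. This is done by estimating the rank of a polynomial matrix in
two ways.

In Sect. \ref{sect:ident} we combine these results to get the bound
for $m$, and in Sect. \ref{sect:equiv} we apply it to the equivalence
problems.

\section{Transducers and Programs} \label{sect:basic}

We write $[n] = \{1, \dots, n\}$, and $\log$ is the logarithm to base
2. The input alphabet is $\Sigma$, the output alphabet is $\Gamma$,
and $\QG$ is the algebra of noncommutative polynomials over $\Gamma$.
The coefficient of a word $u$ in $f \in \QG$ is $(f,u)$. If $M$
assigns a matrix to every letter of $\Gamma$, then $f[M]$ is the
value of $f$ at these matrices.

We call $f$ an \emph{$m$-identity}, if $f[M] = 0$ for all $M: \Gamma
\to \Q^{m \times m}$. Then $f$ vanishes on the $m \times m$ matrices
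over every commutative $\Q$-algebra, it is an $m'$-identity for all
$m' \leq m$, and its homogeneous components are $m$-identities.

Let $\Xi = \{x_1, \dots, x_k\}$ be a set of \emph{registers}. An
\emph{update} is a mapping $\sigma: \Xi \to (\Xi \cup \Gamma)^*$ such
that every register occurs at most once in $\sigma(x_1) \cdots
\sigma(x_k)$. A \emph{transducer} $T$ consists of
\begin{enumerate}
\item finitely many states, each with a rational initial weight,
\item finitely many transitions $(q, a, \lambda, \sigma, q')$, where
    $q, q'$ are states, $a \in \Sigma$, $\lambda \in \Q$ and $\sigma$
    is an update,
\item finitely many final rules $(q, \lambda, \omega)$, where $q$ is
    a state, $\lambda \in \Q$ and $\omega \in (\Xi \cup \Gamma)^*$
    contains every register at most once.
\end{enumerate}
The \emph{size} of $T$ is the total number of its states,
transitions, final rules and occurrences of letters of $\Gamma$.

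A \emph{run} on $w \in \Sigma^*$ starts in some state with empty
registers, follows transitions that read $w$, and ends with a final
rule of the last state. Each transition replaces the content of every
register $x$ by the value of $\sigma(x)$. The output of the run is
the value of $\omega$. Its weight is the product of the initial
weight and of the numbers $\lambda$ that were used. We let $T(w) \in
\QG$ be the sum of the outputs of all runs on $w$, multiplied by
their weights. Two transducers $T_1, T_2$ are \emph{equivalent}, if
$T_1(w) = T_2(w)$ for all $w$. If all weights are 0 or 1, this is
multiplicity equivalence. If they are probabilities, it is the
equality of the output distributions.

\begin{example}
Let $\Sigma = \{a\}$ and $\Gamma = \{b, c\}$. Consider a transducer
that at every step appends $b$ or $c$ to one of the registers $x_1,
x_2$, each of the four choices having weight $1/4$, and finally
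outputs $x_1 x_2$. It maps $a^\ell$ to $(b+c)^\ell / 2^\ell$. So does
a transducer that uses only $x_1$, although the contents of the
registers are distributed very differently.
\end{example}

A transducer is \emph{exact}, if every register occurs exactly once
in each update and in each final rule.

\begin{lemma} \label{lem:exact}
For a transducer of size $\tau$ with $k$ registers we can construct
an equivalent exact transducer of size at most $2^k \tau$ with $k$
registers.
\end{lemma}
\begin{proof}
We guess which registers will reach the output. The new states are
the pairs $(q, A)$, where $A \subseteq \Xi$, and the initial weight
of $(q, A)$ is that of $q$. A final rule $(q, \lambda, \omega)$ is
attached to $(q, A)$, where $A$ is the set of registers in $\omega$.
For every transition $(q, a, \lambda, \sigma, q')$ and every $A'
\subseteq \Xi$, we replace $\sigma(x)$ by the empty word for $x
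\notin A'$ and get a transition from $(q, A)$ to $(q', A')$, where
$A$ is the set of registers that still occur in the update. The sets
are determined from the end of a run to its beginning, so the old and
new runs are in bijection. In a state $(q, A)$ the registers outside
$A$ are empty, and thus we can append them to $\sigma(x_1)$ or to
$\omega$.
\end{proof}

\begin{lemma} \label{lem:linear}
Let $T$ be an exact transducer of size $\tau$ with $k$ registers and
let $M: \Gamma \to \Q^{m \times m}$. If $T(w)[M] \ne 0$ for some $w$,
then this holds for some $w$ with $|w| < \tau m^{2k}$. For fixed $k$,
the existence of such a word can be decided in polynomial time.
\end{lemma}
\begin{proof}
When the letters are replaced by matrices, the expressions
$\sigma(x_1) \otimes \dots \otimes \sigma(x_k)$ and $\omega$ are
multilinear in $x_1, \dots, x_k$. So they define linear mappings on
$(\Q^{m \times m})^{\otimes k}$. Take the direct sum of one copy of
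this space for each state. We get an initial vector $v$, an
endomorphism $A_a$ for each $a \in \Sigma$ and a linear mapping
$\phi$ such that
\begin{math}
    T(a_1 \cdots a_\ell)[M] = \phi(A_{a_\ell} \cdots A_{a_1} v).
\end{math}
The subspace spanned by the vectors $A_{a_\ell} \cdots A_{a_1} v$
with $\ell \leq i$ grows strictly with $i$ until it becomes constant,
and its dimension is at most $\tau m^{2k}$. This proves the first
claim. The second one is the usual zeroness test for weighted
automata \cite{Tz92}.
\end{proof}

A \emph{border} of a set $U \subseteq [n]$ is a number $x \in [n-1]$
such that exactly one of $x$ and $x+1$ is in $U$. A
\emph{$p$-program} of degree $n \geq 1$ is a finite acyclic directed
multigraph with a source, a sink and rational weights on the edges.
Every vertex $v$ has a set $\pos(v) \subseteq [n]$ with at most $p$
borders. This set is $\varnothing$ for the source and $[n]$ for the
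sink. An edge either leaves the set unchanged, or adds one position
to it and writes a specified letter in this position. Thus every path
from the source to the sink writes a word of length $n$. The program
\emph{computes} the sum of these words, each multiplied by the
product of the weights on its path. The \emph{size} of the program is
its number of vertices. If the program computes a nonzero polynomial,
its size is larger than $n$.

The branching programs of Nisan \cite{Ni91} write from left to right,
so they are 1-programs. Programs in which every set $\pos(v)$ is an
interval have been studied in \cite{ArRa16}.

\begin{lemma} \label{lem:program}
Let $T$ be an exact transducer of size $\tau$ with $k$ registers, let
$w \in \Sigma^*$ and let $L = \tau (|w| + 2)$. The degree of $T(w)$
is less than $L$, and each of its homogeneous components of positive
degree is computed by a $4k$-program of size at most $L^{4k+3}$.
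\end{lemma}
\begin{proof}
A run writes at most $\tau (|w| + 1)$ letters. Fix a degree $n < L$.
A \emph{layout} assigns to every register $x$ two numbers $0 \leq l_x
\leq r_x \leq n$, meaning that the content of $x$ will occupy the
positions $l_x + 1, \dots, r_x$ of the output. The vertices are the
source, the sink and the triples $(i, q, \theta)$, where $0 \leq i
\leq |w|$, $q$ is a state and $\theta$ is a layout. The set $\pos(i,
q, \theta)$ is the union of the $k$ intervals given by $\theta$.

The source is joined, with the initial weight of $q$, to every $(0,
q, \theta)$ in which $l_x = r_x$ for all $x$. A transition $(q, a,
\lambda, \sigma, q')$ reading the $i$th letter of $w$ gives an edge
of weight $\lambda$ from $(i-1, q, \theta)$ to $(i, q', \theta')$
whenever the layouts are compatible. This means that if the symbols
of any $\sigma(x)$ are placed one after another from $l'_x$ onwards,
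a letter taking one position and a register $z$ taking $r_z - l_z$
positions, then each register $z$ starts from $l_z$ and the word ends
at $r'_x$. The edge writes the letters of $\sigma$ in the positions
obtained in this way. The final rules give edges to the sink
similarly, with $\omega$ placed between $0$ and $n$. In a run whose
output has length $n$, the lengths of the registers are determined
forwards and their places backwards. Hence these runs are in
bijection with the paths from the source to the sink.

We remove the vertices that are not on such paths, and subdivide the
edges so that their letters are written one at a time from left to
right. Every set $\pos(v)$ is then a union of at most $2k$ intervals.
The number of vertices is at most $2 + L^{2k+1} + L^{4k+1} \leq
L^{4k+3}$.
\end{proof}

\section{Polynomials of Words} \label{sect:poly}

In this section we write generic matrices in a special basis. It is a
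version of the Pauli basis, chosen so that all of its elements are
congruent to the identity matrix. Let
\begin{equation*}
    B_{00} = I, \quad
    B_{10} = \begin{pmatrix} 1 & \sqrt2 \\ 0 & -1 \end{pmatrix}, \quad
    B_{01} = \begin{pmatrix} 1 & 0 \\ -\sqrt2 & -1 \end{pmatrix}, \quad
    B_{11} = \begin{pmatrix} -1 & -\sqrt2 \\ \sqrt2 & 1 \end{pmatrix}.
\end{equation*}
These matrices are linearly independent, $B_{10}^2 = B_{01}^2 = I$
and $B_{10} B_{01} = - B_{01} B_{10} = B_{11}$. For $m = 2^j$, let
$G_m = (\Z / 2\Z)^{2j}$. The $j$-fold Kronecker products of the four
matrices form a basis $(B_\alpha)_{\alpha \in G_m}$ of $\Q(\sqrt2)^{m
\times m}$, and
\begin{equation} \label{eq:basis}
    B_\alpha B_\beta = \pm B_{\alpha + \beta},
    \qquad
    B_\alpha \equiv I \pmod{\sqrt2}.
\end{equation}
The congruence is in the ring $\Z[\sqrt2]$, where an integer is
divisible by $\sqrt2$ if and only if it is even.

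Let $\y$ be the tuple of commuting variables $y_{a,\alpha}$, where $a
\in \Gamma$ and $\alpha \in G_m$. The polynomial of a word $v = a_1
\cdots a_n$ is
\begin{equation*}
    P_v(\y) = \sum_{\alpha_1, \dots, \alpha_n \in G_m}
        \pm \, y_{a_1,\alpha_1} \cdots y_{a_n,\alpha_n},
\end{equation*}
where the sign is the one in $B_{\alpha_1} \cdots B_{\alpha_n} = \pm
B_{\alpha_1 + \dots + \alpha_n}$. It is homogeneous of degree $n$,
and $P_\eps = 1$. For $f \in \QG$ we let $P_f = \sum_v (f,v) P_v$. We
write $P^m_v$ when the dimension needs to be shown.

\begin{example}
Let $m = 2$, and abbreviate $y_{a,10}, y_{a,01}, y_{a,11}$ as $a_1,
a_2, a_3$, and similarly for $b$. Then
\begin{equation*}
    P_{ab} - P_{ba} = 2 (a_1 b_2 - a_2 b_1 + a_1 b_3 - a_3 b_1
        + a_3 b_2 - a_2 b_3).
\end{equation*}
\end{example}

Let $\Phi$ be the linear mapping from polynomials to matrices that
multiplies each monomial $y_{a_1,\alpha_1} \cdots y_{a_n,\alpha_n}$
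by $B_{\alpha_1 + \dots + \alpha_n}$. It is injective. If $Y(a) =
\sum_\alpha y_{a,\alpha} B_\alpha$ for $a \in \Gamma$, then
\begin{equation} \label{eq:phi}
    f[Y] = \Phi(P_f).
\end{equation}

\begin{lemma} \label{lem:generic}
A polynomial $f \in \QG$ is an $m$-identity if and only if $P^m_f =
0$.
\end{lemma}
\begin{proof}
The matrices $Y(a)$ can be specialized to arbitrary matrices over
$\Q(\sqrt2)$. Thus $f$ is an $m$-identity if and only if $f[Y] = 0$,
and we can use \eqref{eq:phi}.
\end{proof}

Let $\y_1, \y_2, \dots$ be disjoint copies of $\y$. For $g \in \QG$
and $D \geq 1$, let
\begin{equation*}
    Q_{g,D} = \sum_{v} (g,v) \sum_{v = v_1 \cdots v_D}
        P_{v_1}(\y_1) \cdots P_{v_D}(\y_D),
\end{equation*}
where the inner sum is over the factorizations in which $v_2, \dots,
v_D$ are nonempty.

A \emph{coloring} is a mapping $\gamma$ from $[D]$ to the positive
integers. If $F \in \Q[\y_1, \dots, \y_D]$, then $F_\gamma$ is
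obtained from $F$ by replacing every $\y_i$ by $\y_{\gamma(i)}$. If
$F \ne 0$, let $F^\circ$ be the positive rational multiple of $F$
whose coefficients are coprime integers. The coloring $\gamma$ is
\emph{good} for $F$, if $(F^\circ)_\gamma$ has an odd coefficient.
Goodness does not depend on the names of the colors, and injective
colorings are good. If a coloring is not good, then neither is any
coloring obtained from it by merging colors.

\begin{theorem} \label{thm:step}
Let $m$ be a power of two, $D \leq m$ and $g \in \QG$. If $Q_{g,D}$
is nonzero and has a good coloring with at most $c$ colors, then $g$
is not a $cm$-identity.
\end{theorem}
\begin{proof}
Let $\gamma: [D] \to [c]$ be a good coloring. We use matrices whose
rows and columns are indexed by $[c] \times [m]$. For a polynomial
$P(\y)$, let $\Psi(P)$ be the block diagonal matrix whose $\kappa$th
block is $\Phi(P)$ with $\y$ replaced by $\y_\kappa$. By
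\eqref{eq:phi}, $\Psi(P_{uv}) = \Psi(P_u) \Psi(P_v)$ for all words
$u, v$. Let $e_i = (\gamma(i), i)$ for $i \in [D]$. These indices are
distinct. For $i < D$, let $Z_i$ be the matrix whose only nonzero
entry is a 1 in the place $(e_i, e_{i+1})$.

Let $z_1, \dots, z_{D-1}$ be new commuting variables and let
\begin{equation*}
    M(a) = (I + z_1 Z_1 + \dots + z_{D-1} Z_{D-1}) \Psi(P_a).
\end{equation*}
The coefficient of $z_1 \cdots z_{D-1}$ in $g[M]$ is
$\Lambda(Q_{g,D})$, where $\Lambda$ is the linear mapping defined on
monomials by
\begin{equation*}
    \Lambda(\mu_1(\y_1) \cdots \mu_D(\y_D))
    = \sum_\pi \Psi(\mu_1) Z_{\pi(1)} \Psi(\mu_2)
        \cdots Z_{\pi(D-1)} \Psi(\mu_D),
\end{equation*}
and $\pi$ runs over the permutations of $[D-1]$.

By \eqref{eq:basis}, $\Psi(\mu_j)$ is diagonal modulo $\sqrt2$, and
its diagonal entry at $e_i$ is congruent to $\mu_j(\y_{\gamma(i)})$.
So, modulo $\sqrt2$, only the identity permutation contributes to the
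entry $(e_1, e_D)$ of the above sum, and this entry is congruent to
$\mu_1(\y_{\gamma(1)}) \cdots \mu_D(\y_{\gamma(D)})$. It follows that
the entry $(e_1, e_D)$ of $\Lambda(Q_{g,D}^\circ)$ is congruent to
$(Q_{g,D}^\circ)_\gamma$, which has an odd coefficient. Thus
$\Lambda(Q_{g,D}) \ne 0$ and $g[M] \ne 0$.
\end{proof}

\section{Two Combinatorial Lemmas} \label{sect:comb}

From here to the end of Sect. \ref{sect:ident}, the number $p \geq 1$
is fixed. If $W$ is a word over $\{+1, -1\}$ and $U$ is a set of its
positions, then $W(U)$ is the sum of the letters in these positions.

The first lemma says that some words cannot be written in a balanced
way with few borders. It is closely related to the theorem of
Chistikov and Vyalyi \cite{ChVy20} that Dyck words have unbounded
re-pairing width, which continues work of Rozoy \cite{Ro87}. We give
a direct proof of the form that we need.

\begin{lemma} \label{lem:word}
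We can compute a word $W \in \{+1, -1\}^s$, where $s \geq 2$, such
that $W([s]) = 0$ and the following holds. If $U_0 \subset U_1
\subset \dots \subset U_s = [s]$, $|U_i| = i$ and every $U_i$ has at
most $p$ borders, then $|W(U_i)| \geq p + 2$ for some $i$.
\end{lemma}
\begin{proof}
Let $W_0 = (+1)(-1)$. For $j \in [p]$, let
\begin{equation*}
    \delta_j = 2(p+1) + 4p^2 + 2p |W_{j-1}|, \quad
    n_j = 2 \delta_j + 4p, \quad
    W_j = (W_{j-1} (+1))^{n_j} (-1)^{n_j}.
\end{equation*}
Every $W_j$ has sum zero. Let $W = W_p$. By a \emph{copy} of $W_j$ we
mean an occurrence in $W$ that comes from this recursion. The letters
added in the definition of $W_j$ have \emph{level} $j$.

Assume that $|W(U_i)| \leq p+1$ for all $i$. The position in $U_i
\smallsetminus U_{i-1}$ is \emph{written at time} $i$. The
\emph{span} of an interval of positions is the smallest interval of
times during which all of them are written. An interval is
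\emph{open} at time $i$, if $U_i$ contains some but not all of its
positions. Of any pairwise disjoint intervals, at most $p$ are open
at the same time.

We will find copies $A_p = W, A_{p-1}, \dots, A_0$ of $W_p, W_{p-1},
\dots, W_0$ with the following property for all $j \geq 1$. If $C_j$
is the suffix $(-1)^{n_j}$ of $A_j$, then the span of $A_{j-1}$ is
contained in the span of $C_j$, and at most $4p$ letters of level $j$
are written during the span of $A_{j-1}$.

Suppose that $A_p, \dots, A_j$ have been found, and let $[\alpha,
\beta]$ be the span of $C_j$. The sum of the letters written during
$[\alpha, \beta]$ has absolute value at most $2(p+1)$. At most $4p^2$
of these letters have level above $j$. The letters of level below $j$
lie in copies of $W_{j-1}$, and only the copies that are open at time
$\alpha - 1$ or $\beta$ can contribute to the sum. So if $\pi$
positive and $\nu$ negative letters of level $j$ are written during
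$[\alpha, \beta]$, then $|\pi - \nu| \leq \delta_j$. Because $\nu
\geq n_j$, we have $\pi \geq \delta_j + 4p$.

Each of the $\pi$ positive letters ends a block $W_{j-1}(+1)$. The
span of this block is contained in $[\alpha, \beta]$, unless the
block is open at time $\alpha - 1$ or $\beta$. Thus at least $\pi -
2p$ copies of $W_{j-1}$ have their spans in $[\alpha, \beta]$. If a
letter of level $j$ is written during the span of such a copy, then
the copy is open at that time, so every letter belongs to at most $p$
of these spans. Hence one of the spans has at most
\begin{equation*}
    \frac{p (\pi + \nu)}{\pi - 2p}
    \leq \frac{p (2 \pi + \delta_j)}{\pi - 2p} \leq 4p
\end{equation*}
letters of level $j$. We take the corresponding copy as $A_{j-1}$.

When one of the two letters of $A_0$ has just been written, the $p+1$
disjoint intervals $A_0, C_1, \dots, C_p$ are all open. This is a
contradiction.
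\end{proof}

We fix this word $W$ and its length $s = 2t$. Because the sum of $W$
is zero, its first half has as many positive letters as its second
half has negative ones. So we can fix a bijection $\rho: [t] \to [s]
\smallsetminus [t]$ such that the letters in the positions $e$ and
$\rho(e)$ always have opposite signs.

We use the theorem of Marcus and Tardos \cite{MaTa04}: if a $d \times
d$ matrix of zeros and ones has more than $2 s^4 \binom{s^2}{s} d$
ones, then for every $s \times s$ permutation matrix $\Pi$ it has an
$s \times s$ submatrix with ones in all the places where $\Pi$ has
ones. Let $\chi = 2 s^4 \binom{s^2}{s} + 1$.

\begin{lemma} \label{lem:matching}
If a graph on $[d]$ has no independent set of at least $d / \chi$
vertices, then it has vertices $z_1 < \dots < z_s$ such that $z_e$
and $z_{\rho(e)}$ are adjacent for all $e \in [t]$.
\end{lemma}
\begin{proof}
By Tur\'an's theorem, a graph of average degree $\Delta$ has an
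independent set of at least $d / (\Delta + 1)$ vertices. So the
adjacency matrix has more than $(\chi - 1) d$ ones. We apply the
theorem of Marcus and Tardos to the permutation that exchanges $e$
and $\rho(e)$ for all $e$. This gives $r_1 < \dots < r_s$ and $c_1 <
\dots < c_s$ such that $r_e$ is adjacent to $c_{\rho(e)}$ and $c_e$
is adjacent to $r_{\rho(e)}$ for all $e \in [t]$. If $r_t < c_{t+1}$,
we take $r_1, \dots, r_t, c_{t+1}, \dots, c_s$. Otherwise $c_t <
r_{t+1}$, and we take $c_1, \dots, c_t, r_{t+1}, \dots, r_s$.
\end{proof}

\section{Colorings} \label{sect:color}

Let $R \geq 1$. A polynomial $F \in \Q[\y_1, \dots, \y_D]$ is
\emph{$R$-splittable}, if the following holds for every partition of
$[D]$ into consecutive intervals $A_1, \dots, A_s$ with at least two
elements each. The polynomial $F$ is a sum of at most $R$ products
$GH$ of polynomials, and for each product there are disjoint sets $U,
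V \subseteq [s]$ such that
\begin{enumerate}
\item $|V| \leq p$ and $|W(U)| \geq p + 2$,
\item $G$ depends only on the tuples $\y_i$ with $i \in A_j$, $j \in
    U \cup V$,
\item $H$ depends only on the tuples $\y_i$ with $i \in A_j$, $j
    \notin U$.
\end{enumerate}
In the applications, $U$ will tell which parts of a word a program
has finished at some moment, and $V$ which parts it has only started.

We will find good colorings by starting with distinct colors and
merging them. The next lemma shows that many colors can be merged at
once. The upper bound for the rank at the end of its proof is the
imbalance argument of Raz \cite{Ra09}, which builds on \cite{Ni91}.
For its use with branching programs and chains of sets, see
\cite{Fa26}.

\begin{lemma} \label{lem:merge}
Let $F \ne 0$ be $R$-splittable, let $\gamma$ be a good coloring for
$F$, let $d \geq 1$ and let
\begin{math}
    N \geq (8 s^3)^{2^d} s \lceil \log 2R \rceil.
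\end{math}
Let $Z_1, \dots, Z_d$ be disjoint intervals of $[D]$, listed from
left to right. Assume that for every $a \in [d]$ there are $N$
distinct colors $\kappa_{a,1}, \dots, \kappa_{a,N}$ that occur in
$Z_a$ and nowhere else. Then there are $i \in [N]$ and $J \subseteq
[d]$ such that $|J| \geq d / \chi$ and the coloring remains good when
the colors $\kappa_{a,i}$, $a \in J$, are merged into one.
\end{lemma}
\begin{proof}
We can assume that $F = F^\circ$. Suppose that the claim is false.

A \emph{configuration} is a tuple $(J_1, \dots, J_N)$ of subsets of
$[d]$. It is \emph{good}, if we get a good coloring by merging, for
each $i$, the colors $\kappa_{a,i}$ with $a \in J_i$. A configuration
is \emph{extended} by replacing some of its empty components by other
sets. A set $J$ is \emph{blocked at} $i$ in a good configuration, if
$J_i = \varnothing$ and replacing $J_i$ by $J$ gives a configuration
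that is not good. Then $J$ is blocked at $i$ also in all good
extensions in which $J_i$ is still empty. A set with at most one
element is never blocked.

First we make the blocked sets nearly independent of the
configuration. Let $\eta = 1 / (8 s^3)$. Consider the triples
consisting of a good configuration $\mathcal C$, a set $I \subseteq
[N]$ and a family $\Ob$ of subsets of $[d]$ such that
\begin{itemize}
\item $\Ob$ contains all sets of at least $d / \chi$ elements,
\item in $\mathcal C$, every set of $\Ob$ is blocked at every $i \in
    I$,
\item $|I| \geq \eta^{|\Ob|} N$.
\end{itemize}
By our supposition, there is such a triple with $\mathcal C =
(\varnothing, \dots, \varnothing)$ and $I = [N]$. We fix a triple for
which $\Ob$ is maximal. The maximality gives the following property.
\begin{quote}
$(*)$ In every good extension of $\mathcal C$, a set that is not in
$\Ob$ is blocked at fewer than $\eta |I|$ elements of $I$.
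\end{quote}

Join two elements of $[d]$ by an edge, if they belong to the same
minimal set of $\Ob$. Every set of $\Ob$ has at least two elements
and contains a minimal one, so it contains an edge. Thus Lemma
\ref{lem:matching} gives vertices $z_1 < \dots < z_s$. For $e \in
[t]$, let $O_e$ be a minimal set of $\Ob$ containing $z_e$ and
$z_{\rho(e)}$. We denote these two vertices by $a_e$ and $b_e$, so
that $a_e$ corresponds to a positive and $b_e$ to a negative letter
of $W$. The sets $O_e \smallsetminus \{a_e\}$ and $O_e \smallsetminus
\{b_e\}$ are not in $\Ob$. Let $n = \lfloor |I| / t \rfloor$ and
choose disjoint sets $I_1, \dots, I_t \subseteq I$ of $n$ elements
each. We have
\begin{equation} \label{eq:n}
    n \geq 2 \log 2R \qquad \text{and} \qquad |I| \leq sn.
\end{equation}

Next we construct many good configurations. Starting from $\mathcal
C$, go through the elements of $I_1 \cup \dots \cup I_t$ in
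increasing order. At $i \in I_e$, if $O_e \smallsetminus \{a_e\}$ or
$O_e \smallsetminus \{b_e\}$ is blocked at $i$ in the current
configuration, then skip $i$. Otherwise choose one of these two sets
as $J_i$ by tossing a fair coin. Every outcome is a good
configuration. By applying $(*)$ to it, we see that the set $K$ of
skipped elements has size at most $s \eta |I| \leq n / (8s)$. The
probability of the outcome is $2^{|K| - tn}$. Summing over all
possible sets $K$, we get
\begin{equation*}
    \sum_K 2^{|K|}
    \leq (8s)^{n/(8s)} \sum_K \Bigl( \frac{2}{8s} \Bigr)^{|K|}
    \leq (8s)^{n/(8s)} \Bigl( 1 + \frac{1}{4s} \Bigr)^{tn}
    \leq 2^{n/4} \cdot 2^{n/4}.
\end{equation*}
The probabilities add up to one, so some $K$ is the skipped set of at
least $2^{tn - n/2}$ outcomes. We fix this $K$ and let $I' = (I_1
\cup \dots \cup I_t) \smallsetminus K$.

For $X, Y \subseteq I'$ we define a coloring $\gamma_{X,Y}$. Start
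from the coloring given by $\mathcal C$, and take a new color $\nu_i$
for every $i \in I'$. For $i \in I' \cap I_e$, replace by $\nu_i$ the
colors $\kappa_{a,i}$ with $a \in O_e \smallsetminus \{a_e, b_e\}$,
the color $\kappa_{a_e,i}$ if $i \in X$, and the color
$\kappa_{b_e,i}$ if $i \in Y$. Let $\mathcal M$ be the matrix whose
entry in the row $X$ and column $Y$ is the polynomial
$F_{\gamma_{X,Y}}$. We estimate its rank over the field of rational
functions.

If $X \cap Y \ne \varnothing$, then $\gamma_{X,Y}$ is not good,
because the sets $O_e$ are blocked at all elements of $I$. On the
other hand, the outcomes counted above give a family $\mathcal X$ of
at least $2^{tn - n/2}$ sets $X$ such that $\gamma_{X, I'
\smallsetminus X}$ is good. Take the rows $X$ and the columns $I'
\smallsetminus X'$, where $X, X' \in \mathcal X$. Modulo 2, the
entries of this submatrix are zero unless $X \subseteq X'$, and they
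are nonzero if $X = X'$. So the submatrix is triangular modulo 2, its
determinant is nonzero, and
\begin{equation} \label{eq:lower}
    \operatorname{rank} \mathcal M \geq 2^{tn - n/2}.
\end{equation}

For the upper bound, extend $Z_{z_1}, \dots, Z_{z_s}$ to a partition
of $[D]$ into intervals $A_1, \dots, A_s$. Each of them has at least
$N \geq 2$ elements. The restriction of $\gamma_{X,Y}$ to $A_j$
depends only on $X \cap I_e$ if $z_j = a_e$, and only on $Y \cap I_e$
if $z_j = b_e$. Thus the bits describing $X$ and $Y$ are divided
among the numbers $j \in [s]$. Each $j$ has at most $n$ bits, and
they are bits of the row if the $j$th letter of $W$ is positive, and
bits of the column if it is negative.

Because $F$ is $R$-splittable, $\mathcal M$ is a sum of at most $R$
matrices, each coming from a product $GH$ with sets $U, V$. Let $U' =
[s] \smallsetminus (U \cup V)$. By fixing the bits of $V$, we divide
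such a matrix into at most $2^{n|V|}$ submatrices. Each of these is
the Kronecker product of a matrix indexed by the bits of $U$ and a
matrix indexed by the bits of $U'$. One of the two signs occurs at
most $(|U| - p - 2)/2$ times in $U$, so the rank of the first factor
is at most $2^{n(|U| - p - 2)/2}$. The rank of the second one is at
most $2^{n|U'|/2}$. Since
\begin{equation*}
    |V| + \frac{|U| - p - 2}{2} + \frac{|U'|}{2}
    = t + \frac{|V| - p - 2}{2} \leq t - 1,
\end{equation*}
the rank of $\mathcal M$ is at most $R \, 2^{tn - n}$. Now
\eqref{eq:lower} gives $R \geq 2^{n/2}$, which contradicts
\eqref{eq:n}.
\end{proof}

The number $N$ in Lemma \ref{lem:merge} grows very fast with $d$.
Therefore we use the lemma only for a constant number of intervals,
but at many scales.

\begin{theorem} \label{thm:color}
For every integer $h \geq 1$ we can compute a number $C_0 \geq 1$,
depending only on $p$ and $h$, such that every nonzero $R$-splittable
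polynomial $F \in \Q[\y_1, \dots, \y_D]$ has a good coloring with at
most $C_0 D^{1/h} \log 2R$ colors.
\end{theorem}
\begin{proof}
Choose $d \geq 2$ so that $\lambda = \chi \lceil \ln d \rceil + 2$ is
at most $d^{1/h}$. Let
\begin{math}
    N = (8 s^3)^{2^d} s \lceil \log 2R \rceil
\end{math}
and $c_j = d N \lambda^j$. Divide $[D]$ into consecutive
\emph{$j$-blocks} of length $d^j$, the last one possibly shorter. We
prove by induction that there is a good coloring in which different
$j$-blocks have no common colors and every $j$-block has at most
$c_j$ colors. For $j = 0$ we take an injective coloring.

Assume that we have such a coloring for $j$. We treat the
$(j+1)$-blocks one after another. Such a block consists of at most
$d$ $j$-blocks. At first, all of its colors are called \emph{fresh}.
Let $\phi_a$ be the current number of fresh colors in the $a$th of
these $j$-blocks, and let
\begin{math}
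    E = \sum_a \max(0, \phi_a - N).
\end{math}
As long as $E > c_j$, we do the following. The number $d'$ of
$j$-blocks with $\phi_a > N$ is at least $E / c_j$. By Lemma
\ref{lem:merge}, applied to these $d' \leq d$ blocks, we can merge at
least $d' / \chi$ fresh colors from different blocks and keep the
coloring good. The resulting color is no longer fresh.

Each step multiplies $E$ by at most $1 - 1/(\chi c_j)$, and at first
$E \leq d c_j$. So there are at most $\chi c_j \lceil \ln d \rceil$
steps. Each of them creates one color that is not fresh, and at most
$c_j + dN \leq 2 c_j$ fresh colors remain in the end. Thus the
$(j+1)$-block has at most $\lambda c_j = c_{j+1}$ colors. This
completes the induction.

For $j = \lceil \log_d D \rceil$ there is only one $j$-block, and
$c_j \leq d N (dD)^{1/h}$.
\end{proof}

\section{Matrix Identities} \label{sect:ident}

We now return to programs. The polynomials that we want to color are
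obtained by reading the output of a program with a weighted
automaton, and we first show that such polynomials are splittable.

Consider a set of at most $\mu$ states, each of which has a
\emph{phase} in $[D]$. For every position $x \in [n]$, letter $a \in
\Gamma$ and states $q, q'$, let $\omega_x(q, a, q') \in \Q[\y_i]$ be
a weight, where $i$ is the phase of $q'$. We require that the weight
is zero if the phase of $q'$ minus the phase of $q$ is not 0 or 1, if
$x = 1$ and the phase of $q$ is not 1, or if $x = n$ and the phase of
$q'$ is not $D$.

\begin{lemma} \label{lem:split}
If $f$ is computed by a $p$-program of degree $n$ and size $S$, then
the polynomial
\begin{equation} \label{eq:automaton}
    F = \sum_{u_1, \dots, u_n \in \Gamma} (f, u_1 \cdots u_n)
        \sum_{q_0, \dots, q_n} \ \prod_{x=1}^n
        \omega_x(q_{x-1}, u_x, q_x)
\end{equation}
is $R$-splittable for $R = S n^s \mu^p$.
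\end{lemma}
\begin{proof}
Let $A_1, \dots, A_s$ be a partition as in the definition. For a
nonzero term of \eqref{eq:automaton}, let $K_j$ be the set of those
$x \in [n]$ for which the phase of $q_x$ is in $A_j$. Every phase
except possibly the first one occurs in $q_1, \dots, q_n$, and $|A_1|
\geq 2$. So $K_1, \dots, K_s$ is a partition of $[n]$ into nonempty
consecutive intervals. There are at most $n^s$ such partitions, and
we treat each of them separately. Fixing the partition means that for
$x \in K_j$ we replace $\omega_x(q, a, q')$ by zero unless the phase
of $q'$ is in $A_j$.

For a vertex $v$ of the program, let $U(v)$ be the set of those $j$
for which $K_j \subseteq \pos(v)$, and let $V(v)$ be the set of the
other $j$ for which $K_j$ intersects $\pos(v)$. Then $|V(v)| \leq p$.
By choosing a position in $\pos(v)$ from every $K_j$ with $j \in
U(v)$, and a position outside $\pos(v)$ from every other $K_j$, we
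see that $U(v)$ has at most $p$ borders. On a path from the source to
the sink, $U(v)$ grows from $\varnothing$ to $[s]$ by at most one
element at a time. By Lemma \ref{lem:word}, the path has a vertex $v$
with $|W(U(v))| \geq p+2$.

We group the paths according to the first such vertex. This gives
\begin{math}
    (f, u) = \sum_v g_v(u) h_v(u),
\end{math}
where $g_v(u)$ depends only on the letters of $u$ in the positions
$\pos(v)$ and $h_v(u)$ only on the other letters. Fix $v$, and fix
the states $q_x$ for the borders $x$ of $\pos(v)$. There are at most
$S \mu^p$ choices. Every other state occurs either only in factors
$\omega_x$ with $x \in \pos(v)$, or only in factors $\omega_x$ with
$x \notin \pos(v)$. Thus the remaining sum is a product $GH$, where
$G$ contains $g_v$ and the factors of the first kind, and $H$
contains $h_v$ and the factors of the second kind. This product has
the required properties for $U = U(v)$ and $V = V(v)$.
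\end{proof}

\begin{theorem} \label{thm:identity}
For all integers $p, h \geq 1$ we can compute a number $C$ with the
following property. If $f \ne 0$ is computed by a $p$-program of
degree $n$ and size $S$, then there is a number
\begin{math}
    m \leq C n^{2/h} (\log S)^h
\end{math}
such that $f$ is not an $m$-identity.
\end{theorem}
\begin{proof}
Let $D \geq 2$ be the smallest power of two such that $D^h \geq n$.
Then $D \leq 2 n^{1/h}$. Let $\mu = D^{2h+3}$ and $R = S n^s \mu^p$.
Let $c$ be the smallest power of two that is at least $\min(D, \, C_0
D^{1/h} \log 2R)$, where $C_0$ comes from Theorem \ref{thm:color}.
Let $m_j = D c^j$ for $0 \leq j \leq h$. We have $c \leq D$, so $m_h
\leq D^{h+1}$. We also have
\begin{math}
    m_h \leq D^2 (2 C_0 \log 2R)^h.
\end{math}
Because $n < S$, the number $\log 2R$ is at most a computable
constant times $\log S$. So it is enough to prove that $f$ is not an
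$m_h$-identity.

Consider partitions of $[n]$ into intervals, where every interval $K$
has a \emph{dimension} $m(K) \in \{m_0, \dots, m_h\}$ and its own
tuple of variables $\y_K$. Let $u|K$ be the factor of $u$ in the
positions $K$. We call a partition \emph{faithful}, if
\begin{equation} \label{eq:faithful}
    \sum_{u} (f, u) \prod_K P^{m(K)}_{u|K}(\y_K) \ne 0.
\end{equation}
The polynomials $P_a$ of the letters are linearly independent, so the
partition into single positions of dimension $m_0$ is faithful.

We claim that if $j < h$ and a faithful partition has $D' \leq D$
consecutive intervals of dimension $m_j$, then it remains faithful
when they are replaced by their union, with dimension $m_{j+1}$.
Applying this to one group of intervals at a time, we get in $h$
rounds a faithful partition with a single interval of dimension
$m_h$. The theorem then follows from Lemma \ref{lem:generic}.

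To prove the claim, let the intervals be $K_1, \dots, K_{D'}$ and let
$K^*$ be their union. Give rational values $\mathbf r_K$ to the
variables of the other intervals $K$ so that the polynomial in
\eqref{eq:faithful} stays nonzero. Let
\begin{equation*}
    g = \sum_u (f, u)
        \Bigl( \prod_{K \cap K^* = \varnothing}
            P^{m(K)}_{u|K}(\mathbf r_K) \Bigr) \, (u|K^*) \in \QG,
\end{equation*}
and form $Q_{g,D'}$ in dimension $m_j$. The part of $Q_{g,D'}$ that
has degree $|K_i|$ in $\y_i$ for every $i$ is the specialized
polynomial \eqref{eq:faithful}, with $\y_{K_i}$ renamed as $\y_i$.
Thus $Q_{g,D'} \ne 0$.

Next we write $Q_{g,D'}$ in the form \eqref{eq:automaton}, with $D'$
phases. By the definitions, a term of $Q_{g,D'}$ is determined by a
word $u$, a factorization $u|K^* = v_1 \cdots v_{D'}$ and a group
element $\alpha_x$ for every position $x$. Call the factors $v_i$ and
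the intervals outside $K^*$ \emph{pieces}. The phase of a position is
1 to the left of $K^*$, $i$ in the factor $v_i$, and $D'$ to the
right of $K^*$. Let $q_x$ consist of the phase of $x$ and of the sum
$\beta_x$ of the group elements from the beginning of the piece of
$x$ up to $x$, and let $q_0 = (1, 0)$. The sequence of these states
determines the factorization and the elements $\alpha_x$.

Whether $x$ begins a piece can be seen from $x$, $q_{x-1}$ and $q_x$.
If it does, the weight at $x$ is the variable $y_{u_x, \beta_x}$ of
this piece. Otherwise it is the variable $y_{u_x, \alpha_x}$ of this
piece, where $\alpha_x = \beta_{x-1} + \beta_x$, multiplied by the
sign in $B_{\beta_{x-1}} B_{\alpha_x} = \pm B_{\beta_x}$. Outside
$K^*$ the variables are replaced by their rational values. Pairs of
states that cannot occur at $x$ get the weight zero. This gives the
form \eqref{eq:automaton}. We can use the same names for the elements
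of the groups of different dimensions, so at most $D m_h^2 \leq \mu$
states are needed.

By Lemma \ref{lem:split}, $Q_{g,D'}$ is $R$-splittable. It has a good
coloring with at most $c$ colors, either the injective one or the one
given by Theorem \ref{thm:color}. Because $D' \leq m_j$, Theorem
\ref{thm:step} shows that $g$ is not an $m_{j+1}$-identity. So
$P_g^{m_{j+1}} \ne 0$ by Lemma \ref{lem:generic}. This polynomial is
obtained from the polynomial \eqref{eq:faithful} of the new partition
by substituting the values $\mathbf r_K$, so the new partition is
faithful.
\end{proof}

Since $h$ is arbitrary, the dimension in Theorem \ref{thm:identity}
is $S^{o(1)}$ for every fixed $p$. For programs that write from left
to right, Bogdanov and Wee \cite{BoWe05} conjectured that $O(\log S)$
is enough. Our bound is weaker, but it holds for all $p$, and this is
what the transducers require.

\section{Equivalence Problems} \label{sect:equiv}

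Lemma \ref{lem:linear} bounds the length of an input in terms of a
dimension, and Theorem \ref{thm:identity} bounds the dimension in
terms of the length. Together they bound both.

\begin{theorem} \label{thm:witness}
For every $k$ we can compute an integer $C_k$ with the following
property. If $T$ is an exact transducer of size $\tau$ with $k$
registers and $T(w) \ne 0$ for some $w$, then there are a word $w$
and a number $m$ such that $|w| < C_k \tau^2$, $m^{2k} \leq C_k \tau$
and $T(w)$ is not an $m$-identity.
\end{theorem}
\begin{proof}
Let $w$ be a shortest word such that $T(w) \ne 0$, and let $L = \tau
(|w| + 2)$. If $T(w)$ is a constant, let $m = 1$. Otherwise apply
Lemma \ref{lem:program} and Theorem \ref{thm:identity}, with $p = 4k$
and $h = 24k$, to a nonzero homogeneous component of positive degree.
This gives a number
\begin{math}
    m \leq C L^{1/(12k)} ((4k+3) \log L)^{24k}.
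\end{math}
In both cases $T(w)$ is not an $m$-identity and $m^{2k} \leq C'
L^{1/3}$, where $C' \geq 1$ can be computed from $k$.

Choose matrices $M$ of dimension $m$ such that $T(w)[M] \ne 0$. By
Lemma \ref{lem:linear} and the minimality of $w$,
\begin{equation*}
    |w| < \tau m^{2k} \leq C' \tau L^{1/3}.
\end{equation*}
Thus $L \leq 3 C' \tau^2 L^{1/3}$, that is, $L^{1/3} \leq \sqrt{3C'}
\, \tau$. Any integer $C_k \geq C' \sqrt{3C'}$ has the required
property.
\end{proof}

\begin{theorem} \label{thm:main}
The equivalence of copyless streaming string transducers with
rational weights is decidable. For every fixed number of registers,
two inequivalent transducers of total size $\tau$ differ on an input
of length $O(\tau^2)$, and the equivalence problem is in coRP.
\end{theorem}
\begin{proof}
Let $T_1$ and $T_2$ have at most $k$ registers. We take the disjoint
union of their states, transitions and final rules over the same $k$
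registers, change the signs of the initial weights of $T_2$, and
apply Lemma \ref{lem:exact}. We get an exact transducer $T$ of size
$\tau' \leq 2^k \tau$ such that $T(w) = T_1(w) - T_2(w)$ for all $w$.
By Theorem \ref{thm:witness}, $T_1$ and $T_2$ are equivalent if and
only if $T(w) = 0$ for the finitely many words of length less than
$C_k \tau'^2$. This proves the first two claims.

For the randomized algorithm, let $m$ be the largest integer such
that $m^{2k} \leq C_k \tau'$, and let $L = \tau' (C_k \tau'^2 + 2)$.
Choose $m \times m$ matrices $M$ whose entries are independent and
uniformly distributed in $[2^{\lceil \log 2L \rceil}]$. By Lemma
\ref{lem:linear}, we can test in polynomial time whether $T(w)[M] =
0$ for all $w$. This always holds if the transducers are equivalent.
Otherwise, for the word $w$ given by Theorem \ref{thm:witness}, some
entry of $T(w)[M]$ is a nonzero polynomial of degree less than $L$ in
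the entries of $M$. By the Schwartz--Zippel lemma, it vanishes with
probability at most $1/2$.
\end{proof}

The constant $C_k$ given by the proof is enormous, and we have not
tried to optimize it.

Finally, we apply the theorem to grammars. A \emph{nonbranching
grammar} is an exact transducer with the input alphabet $\{a\}$ in
which every cycle of transitions writes at least one letter. It
generates the series $\sum_{\ell \geq 0} T(a^\ell)$, where every word
is the output of only finitely many runs. These are the weighted
multiple context-free grammars \cite{Se91} that are nondeleting and
cycle-free and have at most one nonterminal on the right-hand side of
each rule. The states are the nonterminals, the registers are their
components, and the runs are the derivations read from the bottom up.
Linear context-free grammars are the case of one register. A grammar
with weights 0 and 1 is \emph{unambiguous}, if all coefficients of
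its series are 0 or 1.

\begin{corollary}
It is decidable whether two nonbranching grammars generate the same
series. In particular, it is decidable whether two unambiguous
nonbranching grammars generate the same language.
\end{corollary}
\begin{proof}
There are only finitely many paths of transitions that write no
letters. By composing these paths with the transitions and final
rules that follow them, we can assume that every transition writes a
letter. Then we replace each transition that writes $j$ letters by a
path of $j$ transitions, and put a path of $j$ transitions in front
of each final rule that writes $j$ letters. The added transitions go
through new states of initial weight zero, have weight one and do not
change the registers. The resulting transducer maps $a^n$ to the
homogeneous component of degree $n$ of the series. Thus the claim
follows from Theorem \ref{thm:main}.
\end{proof}

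\begin{thebibliography}{99}

\bibitem{AlCe10}
R. Alur and P. \v Cern\'y.
Expressiveness of streaming string transducers.
In \emph{Proc. FSTTCS}, pp. 1--12, 2010.

\bibitem{AlCe11}
R. Alur and P. \v Cern\'y.
Streaming transducers for algorithmic verification of single-pass
list-processing programs.
In \emph{Proc. POPL}, pp. 599--610, 2011.

\bibitem{AlDe11}
R. Alur and J. V. Deshmukh.
Nondeterministic streaming string transducers.
In \emph{Proc. ICALP}, LNCS 6756, pp. 1--20, 2011.

\bibitem{AmLe50}
S. A. Amitsur and J. Levitzki.
Minimal identities for algebras.
\emph{Proc. Amer. Math. Soc.} 1, pp. 449--463, 1950.

\bibitem{Ar19}
V. Arvind, P. S. Joglekar, P. Mukhopadhyay and S. Raja.
Randomized polynomial-time identity testing for noncommutative
circuits.
\emph{Theory of Computing} 15, article 7, 2019.

\bibitem{ArRa16}
V. Arvind and S. Raja.
Some lower bound results for set-multilinear arithmetic computations.
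\emph{Chicago J. Theoret. Comput. Sci.}, article 6, 2016.

\bibitem{Ba23}
N. Balaji, L. Clemente, K. Nosan, M. Shirmohammadi and J. Worrell.
Multiplicity problems on algebraic series and context-free grammars.
In \emph{Proc. LICS}, 2023. arXiv:2304.14145.

\bibitem{BoWe05}
A. Bogdanov and H. Wee.
More on noncommutative polynomial identity testing.
In \emph{Proc. CCC}, pp. 92--99, 2005.

\bibitem{Fa26}
T. Bor\'em Fabris, N. Limaye, S. Srinivasan and A. Yehudayoff.
Multilinear algebraic branching programs and the min-partition rank
method.
In \emph{Proc. CCC}, LIPIcs 383, article 22, 2026.

\bibitem{ChVy20}
D. Chistikov and M. Vyalyi.
Re-pairing brackets.
In \emph{Proc. LICS}, 2020. arXiv:1904.08402.

\bibitem{Fi25}
E. Filiot, I. Jecker, C. L\"oding, A. Muscholl, G. Puppis and
S. Winter.
Finite-valued streaming string transducers.
\emph{TheoretiCS} 4, article 1, 2025.

\bibitem{Gr68}
T. V. Griffiths.
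The unsolvability of the equivalence problem for $\Lambda$-free
nondeterministic generalized machines.
\emph{J. ACM} 15, pp. 409--413, 1968.

\bibitem{HaKa91}
T. Harju and J. Karhum\"aki.
The equivalence problem of multitape finite automata.
\emph{Theoret. Comput. Sci.} 78, pp. 347--355, 1991.

\bibitem{Ma22}
V. Makarov.
Why the equivalence problem for unambiguous grammars has not been
solved back in 1966?
arXiv:2212.03786, 2022.

\bibitem{MaTa04}
A. Marcus and G. Tardos.
Excluded permutation matrices and the Stanley--Wilf conjecture.
\emph{J. Combin. Theory Ser. A} 107, pp. 153--160, 2004.

\bibitem{MuPu19}
A. Muscholl and G. Puppis.
Equivalence of finite-valued streaming string transducers is
decidable.
In \emph{Proc. ICALP}, article 122, 2019.

\bibitem{Ni91}
N. Nisan.
Lower bounds for non-commutative computation.
In \emph{Proc. STOC}, pp. 410--418, 1991.

\bibitem{Ra09}
R. Raz.
Multi-linear formulas for permanent and determinant are of
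super-polynomial size.
\emph{J. ACM} 56(2), article 8, 2009.

\bibitem{Ro87}
B. Rozoy.
The Dyck language $D_1'^*$ is not generated by any matrix grammar of
finite index.
\emph{Inform. and Comput.} 74, pp. 64--89, 1987.

\bibitem{Se91}
H. Seki, T. Matsumura, M. Fujii and T. Kasami.
On multiple context-free grammars.
\emph{Theoret. Comput. Sci.} 88, pp. 191--229, 1991.

\bibitem{Tz92}
W.-G. Tzeng.
A polynomial-time algorithm for the equivalence of probabilistic
automata.
\emph{SIAM J. Comput.} 21, pp. 216--227, 1992.

\bibitem{Wo13}
J. Worrell.
Revisiting the equivalence problem for finite multitape automata.
In \emph{Proc. ICALP}, LNCS 7966, pp. 422--433, 2013.

\end{thebibliography}

\end{document}
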